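\documentclass{amsart}

\usepackage{times}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\def\ccc{\mathbb{C}}
\def\rrr{\mathbb{R}}
\def\fa{\mathfrak{a}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\cV{\mathcal{V}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Non-negative curvature and nearly maximal symmetry rank]{Manifolds with non-negative curvature and nearly maximal symmetry rank}
\author{Claude}
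\date{Autonomous unpublished manuscript}


\begin{abstract}
We describe the closed, simply connected, real analytic $n$-manifolds of non-negative sectional and positive Ricci curvature whose symmetry rank $k$ is close to $2n/3$. Each is built from a non-negatively curved manifold of dimension at most $13(2n-3k)$ by a sequence of double disk bundle constructions, all but at most $2n-3k$ of which add a twisted $3$-sphere factor. In particular, at bounded distance from the maximal symmetry rank, the Bott Conjecture for these manifolds reduces to finitely many dimensions.
\end{abstract}

\maketitle

\section{Introduction and main results}

The \emph{symmetry rank} of a closed Riemannian manifold $M$, written $\mathrm{symrank}(M)$, is the dimension of a maximal torus of its isometry group. In positive curvature, Grove and Searle \cite{GS} determined its largest value and the manifolds attaining it. Wilking \cite{Wi} then showed that much of this rigidity survives down to about half of the largest value. Our aim is to find a counterpart of the second phenomenon in non-negative curvature.

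Galaz-Garc\'ia and Searle \cite{GGS} conjectured that a closed, simply connected, non-negatively curved $n$-manifold has symmetry rank at most $2n/3$, with equality only for products of $3$-spheres. They classified the manifolds of maximal symmetry rank for $n\leq 6$, and Escher and Searle \cite{ES2} did so for $n\leq 9$. The rationally elliptic case is treated in \cite{GKR}. Below the maximal rank, there are classifications in dimensions at most $6$ (see \cite{ES1} and its references). There are also classifications for $T^k$-actions having an isotropy group of dimension at least $n-k-1$, due to Wiemeler \cite{Wie}, Escher and Searle \cite{ES2}, and Dong, Escher and Searle \cite{DES}.

We measure the distance from the maximal rank by the \emph{defect}
\[
\delta=2n-3\,\mathrm{symrank}(M).
\]
Taking the product with a round $S^3$ does not change the defect. Every non-negatively curved manifold is therefore a factor of manifolds whose defect is small compared with their dimension. The most one can expect is that $M$ consists of $3$-spheres and of a remainder whose dimension is controlled by $\delta$. We prove a theorem of this kind, with no hypothesis on the isotropy groups.

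The universal cover of a closed, non-negatively curved manifold splits isometrically as the product of a Euclidean space and a closed, simply connected manifold \cite{CG}. We call the latter its \emph{core}. We say that $M'$ is an \emph{$S^3$-extension} of $M''$ if $M'$ is diffeomorphic to $(S^3\times P)/T^2$, where $P$ is a principal circle bundle over a closed manifold with universal cover $M''\times\rrr$, and $T^2$ acts in the standard way on $S^3$ and freely on the product. In this case $\pi_j(M')\cong\pi_j(S^3)\oplus\pi_j(M'')$ for $j\geq 3$. Our first main result is proved in section~\ref{S:A}.

\begin{thma}
Let $M^n$ be a closed, simply connected, real analytic Riemannian manifold with non-negative sectional curvature, positive Ricci curvature and defect $\delta$. There is a chain of closed, totally geodesic submanifolds
\[
M=F_0\supset F_1\supset\cdots\supset F_s,
\]
in which each $F_i$ is a codimension two fixed point component of an isometric circle action on $F_{i-1}$, and whose cores $M_i$ have the following properties.
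\begin{itemize}
\item[(1)] $\dim M_s\leq 13\,\delta$.
\item[(2)] $M_{i-1}$ is an $S^3$-extension of $M_i$ for all but at most $\delta$ values of $i$, and for at least $n/3-5\delta$ values of $i$.
\item[(3)] $M$ is rationally elliptic if and only if $M_s$ is.
\end{itemize}
\end{thma}

Theorem~A has content as soon as $\mathrm{symrank}(M)>29n/45$. Recall that the Bott Conjecture asserts that closed, simply connected, non-negatively curved manifolds are rationally elliptic. By (1) and (3), for the manifolds in Theorem~A with symmetry rank at least $2n/3-j$, it follows from the Bott Conjecture in dimensions at most $39j$, whatever the value of $n$. Manifolds of almost maximal symmetry rank $[2n/3]-1$ have $\delta\leq 5$, so for them $\dim M_s\leq 65$. The bound in (1) is of the right order. Indeed, the product of bi-invariant metrics on $SU(3)^a\times (S^3)^b$ has $\delta=4a$, and no chain as above removes the factor $SU(3)^a$.

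The main difficulty is that a large torus need not contain any circle with a fixed point component of codimension two. A generic subtorus $T^{2b-1}\subset T^{2b}$ acting on $(S^3)^b$ is an example. We show that the curvature forces the missing circles to exist as additional isometries. The starting point is our second main result, which holds for smooth metrics and is proved in section~\ref{S:B}.

\begin{thmb}
Let $T^k$ act effectively and isometrically on a closed, connected $n$-manifold $M$ with non-negative sectional and positive Ricci curvature. Let $K$ be the identity component of an isotropy group of the largest dimension $r$. Let $L$ be a component of the fixed point set of $K$, of codimension $2c$, and put $\ell=\dim L/T^k$. Then the orbits in $L$ have dimension $m\leq c+\frac54\ell$. Equivalently,
\[
2n-3k\geq \tfrac34\,\ell+3(c-r).
\]
\end{thmb}

Since $r\leq c$, this includes the bound $k\leq 2n/3$. For $\ell=0$ it gives $m\leq n/3$, which is sharp for products of $3$-spheres.

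We remark that Theorem~A falls short of the statement one would like in two ways. We do not know how to remove analyticity or the positivity of the Ricci curvature, and the constants are unlikely to be optimal. Both hypotheses hold for simply connected torus quotients of products of round spheres, and for non-negatively curved Einstein metrics on closed, simply connected manifolds.

The closest earlier extension theorem is Theorem~A of \cite{DES}. It adds one circle, acting smoothly, when there is an isotropy group of dimension $n-k-1$. Our passage from codimension two fixed point sets to topology uses Spindeler's theorem \cite{Sp} in the same way as \cite{Wie,GKRW}; see also W\"orner's splitting theorem \cite{Wo}. Section~\ref{S:B} starts from Berger's idea of minimizing the length of a Killing field. We also use an algebraic lemma of Florit \cite{Fl}. Jacobi fields along flats were studied by Pro and Wilhelm \cite{PW}, and Burago \cite{Bu} shows that equation \eqref{e:L} below need not have periodic solutions on a flat torus.

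\section{Proof of Theorem~A}\label{S:A}

Subsections~\ref{SS:flat} and \ref{SS:rank} contain facts about smooth metrics, and they are the only part of this section used in the proof of Theorem~B. We apply Theorem~B in subsection~\ref{SS:choice}. All manifolds are connected and have non-negative sectional curvature.

\subsection{Flat orbits}\label{SS:flat}

Let a torus $T$ act isometrically on $M$. We regard the elements of its Lie algebra $\ft$ as Killing fields. For $X,Y\in\ft$ put
\[
N_Xv=\nabla_vX,\qquad R_{XY}v=\tfrac12\big(R(v,X)Y+R(v,Y)X\big),\qquad R_X=R_{XX}\geq0 .
\]
The operator $N_X$ is skew-symmetric, $\nabla_vN_X=R(v,X)$, and
\begin{equation}\label{e:K}
\begin{gathered}
N_XY=N_YX=-\tfrac12\nabla\la X,Y\ra,\\
H_{XY}:=\tfrac12\nabla^2\la X,Y\ra=-\tfrac12(N_XN_Y+N_YN_X)-R_{XY}.
\end{gathered}
\end{equation}
Since $R(\cdot,w)w\geq0$, we have $|R(u,w)w|^2\leq C|w|^2\la R(u,w)w,u\ra$, with $C$ locally bounded. In particular $R(u,w)w=0$ if $u$ and $w$ span a plane of zero curvature. Polarizing in $w$ and using the Bianchi identity, we also obtain, with another constant,
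\begin{equation}\label{e:CS}
|R(\cdot,u)|^2\leq C\Ric(u,u).
\end{equation}

A subspace $\fa\subset\ft$ is \emph{flat at $x$} if it injects into $T_xM$ and $N_XY=0$ at $x$ for all $X,Y\in\fa$. Then $X\mapsto\exp(X)x$ is a totally geodesic isometric immersion of the Euclidean space $\fa$. Let $\nu$ be its normal space at $x$, which is invariant under $N_X$ and $R_{XY}$. The action identifies normal fields with functions $J\colon\fa\to\nu$, and the normal connection with $\nabla_X=\partial_X+N_X$. We allow complex values, and we call $J$ a \emph{solution} if, for all $X,Y\in\fa$,
\begin{equation}\label{e:L}
\begin{aligned}
\cL_{XY}J&:=\tfrac12(\nabla_X\nabla_Y+\nabla_Y\nabla_X)J+R_{XY}J\\
&\phantom{:}=\partial_X\partial_YJ+N_X\partial_YJ+N_Y\partial_XJ-H_{XY}J=0 .
\end{aligned}
\end{equation}
A solution restricts to a Jacobi field on every line. Given $\theta\in\fa^*$, put
\[
D_X=N_X+i\theta(X),\qquad \Lambda_{XY}=\tfrac12(D_XD_Y+D_YD_X)+R_{XY},\qquad\Lambda_X=\Lambda_{XX}.
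\]
The field $e^{i\theta}z$ is a solution exactly when $\Lambda_{XY}z=0$ for all $X,Y$. If $z\neq0$, we call it a \emph{mode} of \emph{frequency} $\theta$.

\begin{lemma}\label{l:star}
For $X,Y\in\fa$ and $z,a,b\in\nu\otimes\ccc$,
\begin{equation}\label{e:star}
\begin{aligned}
|\Lambda_{XY}z+D_Xb+D_Ya|^2-\re\la\Lambda_Xz+2D_Xa,\Lambda_Yz+2D_Yb\ra&\\
+\la\Lambda_Xb,b\ra+\la\Lambda_Ya,a\ra-2\re\la\Lambda_{XY}a,b\ra&\geq0 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $J$ be a real normal field. The perturbed immersion $\exp(\epsilon J)$ has second fundamental form $\epsilon\cL J+O(\epsilon^2)$. Its metric differs from the flat one by $\epsilon^2\gamma+O(\epsilon^3)$, where $\gamma_{XY}=\la\nabla_XJ,\nabla_YJ\ra-\la R_{XY}J,J\ra$. The curvature of $M$ on its tangent planes is non-negative, so the coefficient of $\epsilon^2$ in the Gauss equation gives
\[
|\cL_{XY}J|^2-\la\cL_{XX}J,\cL_{YY}J\ra+\partial_X\partial_Y\gamma_{XY}-\tfrac12\partial_Y^2\gamma_{XX}-\tfrac12\partial_X^2\gamma_{YY}\geq0 .
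\]
Let $X,Y$ be independent. Add the inequalities for the real and imaginary parts of $J=e^{i\theta}p$, where $p$ is affine, $p(0)=z$, $\partial_Xp=a$ and $\partial_Yp=b$. We have $\nabla_XJ=e^{i\theta}(a+D_Xp)$, and similarly for $Y$. Hence $\gamma_{XY}$ equals $-\la\Lambda_{XY}p,p\ra$ up to an affine function, and similarly for $\gamma_{XX}$ and $\gamma_{YY}$. Evaluation at the origin gives \eqref{e:star}. The case of dependent $X,Y$ follows by continuity when $\dim\fa\geq2$, and it is not needed otherwise.
\end{proof}

A \emph{block} is a complex subspace $\cV\subset\nu\otimes\ccc$ invariant under all $N_X$ and $R_{XY}$, for $X,Y\in\fa$. The orthogonal complement of a block is a block. For a non-zero block, let $\sigma(X)$ be the largest real number $s$ such that $(N_X+is)^2+R_X$ has a non-negative eigenvalue on $\cV$. Every eigenvalue $s$ of $iN_X$ has this property. So if $\theta(X)=\sigma(X)$, then on $\cV$
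\[
iD_X\leq0,\qquad\Lambda_X\leq0,\qquad\ker\Lambda_X\neq0 .
\]
The function $\sigma$ is semialgebraic and positively homogeneous. There is therefore an open dense set $\cO\subset\fa$ on which $\sigma$ is smooth and the kernels of $D_X$ and $\Lambda_X$ have locally constant dimension.

\begin{lemma}\label{l:mode}
Let $X\in\cO$ and $\theta=d\sigma_X$. One of the following holds on $\cV$.
\begin{itemize}
\item[(1)] $\ker D_X$ is a non-zero block on which all $R_{YZ}$ vanish.
\item[(2)] $iD_X<0$, and $e^{i\theta}z$ is a solution for every $z\in\ker\Lambda_X$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $0\neq z\in\ker D_X$. As $\Lambda_X\leq0\leq R_X$, we have $\Lambda_Xz=R_Xz=0$. Extend $z$ to a smooth section of these kernels near $X$, and let $z'$ be its derivative in a direction $Y$. Then
\[
D_Yz+D_Xz'=0,\qquad 2\Lambda_{XY}z+\Lambda_Xz'=0 .
\]
The non-negative form \eqref{e:star} vanishes at the triple $(0,0,z)$, so its derivative with respect to $a$ vanishes there. This says that $\Lambda_{XY}z=2D_XD_Yz$. It follows that $\Lambda_Xz'=4D_X^2z'$, that is, $R_Xz'=3D_X^2z'$. Pairing with $z'$ gives $D_Xz'=0$, and hence $D_Yz=0$. Thus the kernel is constant near $X$ and invariant under all $N_Y$. It is annihilated by $R_{X'}$ for all $X'$ near $X$, and (1) follows.

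Suppose now that $D_X$ is invertible, and let $z\in\ker\Lambda_X$. Differentiating as before shows that $\Lambda_{XY}z\perp\ker\Lambda_X$. Take $a=0$ and $b=-D_X^{-1}\Lambda_{XY}z$ in \eqref{e:star}. We get $\la\Lambda_Xb,b\ra\geq0$, so $b\in\ker\Lambda_X$, and therefore $\la D_Xb,b\ra=0$. Since $iD_X<0$, we conclude that $b=0$ and $\Lambda_{XY}z=0$. Now \eqref{e:star} vanishes at $(z,0,0)$, and its derivative with respect to $a$ gives $D_X\Lambda_Yz=0$. So $\Lambda_Yz=0$ for all $Y$, and (2) follows by polarization.
\end{proof}

Splitting off blocks of type (1) repeatedly, we can write any block as an orthogonal sum $\cV'\oplus\cV''$ of blocks. Here all $R_{XY}$ vanish on $\cV''$, and either $\cV'=0$ or only case (2) occurs on $\cV'$. We call $\cV'$ a \emph{reduced part}.

\subsection{The rank of the Ricci tensor along a flat orbit}\label{SS:rank}

Let $\rk(\cV)$ be the rank of the non-negative quadratic form $X\mapsto\tr(R_X|_\cV)$ on $\fa$. It is subadditive in $\cV$, and $\rk(\nu\otimes\ccc)=\dim\fa$ if the Ricci curvature is positive.

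\begin{proposition}\label{p:rank}
\begin{itemize}
\item[(1)] Every block satisfies $\rk(\cV)\leq\dim_\ccc\cV$.
\item[(2)] Let $\nu'\subset\nu$ be a real subspace whose complexification is a block. Let $\nu^0$ be the space of values $J(0)$ of affine solutions $J\colon\fa\to\nu'$. Then
\[
\rk(\nu'\otimes\ccc)\leq\dim\nu'-\tfrac12\dim\nu^0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
For solutions $J,J'$, the expression $i\la\nabla_YJ,J'\ra-i\la J,\nabla_YJ'\ra$ is constant on the line $\rrr Y$. Its value $\Omega_Y(J,J')$ is Hermitian in $J,J'$ and linear in $Y$. Constancy implies that modes of different frequencies are $\Omega_Y$-orthogonal, first for generic $Y$ and then for all $Y$. Likewise, a mode of non-zero frequency is orthogonal to every affine solution. For a mode $J=e^{i\theta}z$ we have $\Omega_Y(J,J)=2\la iD_Yz,z\ra$. Finally, $\Omega_Y(J,J)=0$ whenever $J(0)=0$.

(1) We construct subspaces $\fa=\fa_0\supset\fa_1\supset\cdots$, each of codimension one in the preceding one, and modes $J_j=e^{i\theta_j}z_j$ for $\fa_{j-1}$. Suppose that $R_X|_\cV\neq0$ for some $X\in\fa_{j-1}$. Then a reduced part $\cV'$ of $\cV$ with respect to $\fa_{j-1}$ is non-zero. Lemma~\ref{l:mode} gives $X_j\in\fa_{j-1}$ and a mode $J_j$ in $\cV'$ such that $iD_{X_j}<0$ on $\cV'$. Let $\fa_j$ be the kernel of the non-zero functional $\kappa_j(Y)=\Omega_Y(J_j,J_j)$ on $\fa_{j-1}$.

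We claim that $\Omega_Y(J_h,J_j)=0$ for $h<j$ and $Y\in\fa_{j-1}$. We may assume that $\theta_h=\theta_j$ on $\fa_{j-1}$. Write $z_h=z'+z''$ in $\cV'\oplus\cV''$. Then $D_{X_j}^2z''=\Lambda_{X_j}z''=0$, so $D_{X_j}z''=0$. Hence $0=\kappa_h(X_j)=2\la iD_{X_j}z',z'\ra$, and $z'=0$. Thus $J_h$ and $J_j$ take values in orthogonal blocks, which proves the claim.

The vectors $z_j$ are linearly independent. Otherwise $J=\sum_{h\leq j}c_hJ_h$ vanishes at the origin for some coefficients with $c_j\neq0$, and $0=\Omega_{X_j}(J,J)=|c_j|^2\kappa_j(X_j)\neq0$. The construction therefore stops after at most $\dim_\ccc\cV$ steps, as required.

(2) Let $\cV'$ be a reduced part of $\nu'\otimes\ccc$, which we may assume to be non-zero. Let $\Theta$ be the set of non-zero differentials $d\sigma_X$, $X\in\cO$. Take $\theta_1,\dots,\theta_p\in\Theta$, distinct up to sign, and corresponding modes $J_j$ from Lemma~\ref{l:mode}. Choose $Y$ such that all $\Omega_Y(J_j,J_j)$ are non-zero. Complex conjugation changes the sign of $\Omega_Y$, so we can make these numbers positive by conjugating some of the modes.

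Choose a real space of affine solutions that evaluates isomorphically onto $\nu^0$. By the same change of sign, its complexification has a subspace $\mathcal{A}$ of dimension at least $\frac12\dim\nu^0$ on which $\Omega_Y\geq0$. Suppose that $J=\sum c_jJ_j+J'$, with $J'\in\mathcal{A}$, vanishes at the origin. Then $\Omega_Y(J,J)=0$, so all $c_j$ vanish, and so does $J'$. Hence $p+\frac12\dim\nu^0\leq\dim\nu'$. In particular, $\Theta$ is finite.

It remains to show that $R_Z=0$ on $\cV'$ if $Z$ is annihilated by $\Theta$. As $X\in\cO$ tends to $\pm Z$, the value $\sigma(X)=d\sigma_X(X)$ tends to $0$. Therefore $(N_Z+is)^2+R_Z\leq0$ on $\cV'$ for all real $s$. Evaluating on the eigenvectors of $iN_Z$ gives $R_Z=0$.
\end{proof}

Suppose that a subtorus $K\subset T$ fixes $x$. Then $N_X$ and $R_{XY}$ commute with the isotropy representation. A sum of non-trivial real weight spaces of $K$, of real dimension $2c'$, complexifies to the sum of two conjugate blocks of dimension $c'$. By Proposition~\ref{p:rank}(1),
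\begin{equation}\label{e:weights}
\text{such a sum of weight spaces has rank at most } c'.
\end{equation}

Affine solutions will come from families of flat orbits, which need not be smooth. For a subset $S$ of a manifold, let $T_pS$ be the common kernel of the differentials at $p$ of the smooth functions that vanish on $S$ near $p$. Identities valid on $S$ can be differentiated along $T_pS$. In particular, if a smooth family of linear maps has constant rank on $S$, then its derivative along $T_pS$ maps the kernel into the image.

\begin{lemma}\label{l:sard}
Let $\pi\colon P\to B$ be a smooth map and let $S\subset P$. For almost every $b\in B$, we have $d\pi(T_pS)=T_bB$ at all points $p\in S\cap\pi^{-1}(b)$.
\end{lemma}

\begin{proof}
If $\dim T_pS=j$, a neighborhood of $p$ in $S$ lies in a $j$-dimensional submanifold $\Sigma$. At each point $p'$ of this neighborhood with $\dim T_{p'}S=j$ we have $T_{p'}S=T_{p'}\Sigma$. Countably many such submanifolds account for all points of $S$. Apply Sard's theorem to each of them.
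\end{proof}

\begin{lemma}\label{l:affine}
Let $\fs\subset\ft$ be a subspace, and let $S$ be the set of pairs $(y,W)$ such that $W\subset\fs$ has a given dimension and is flat at $y$. If $\dot y\in T_yM$ is the first component of a vector in $T_{(y,W)}S$, then the normal part of $\dot y$ is the initial value of an affine solution for $W$.
\end{lemma}

\begin{proof}
Represent the second component by a linear map $\Gamma\colon W\to\fs$. Differentiating the identity $\nabla\la Y,Z\ra=0$ and using \eqref{e:K}, we get $H_{YZ}\dot y=N_Y\Gamma Z+N_Z\Gamma Y$ for $Y,Z\in W$. The Hessian of an invariant function at a critical point annihilates the tangent space of the orbit. So the normal part of $Y\mapsto\dot y+(\Gamma Y)(y)$ solves \eqref{e:L}.
\end{proof}

\subsection{Parallel fields and flat planes}\label{SS:parallel}

For the rest of this section all metrics are real analytic.

\begin{lemma}\label{l:2d}
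Let $T$ act isometrically, with cohomogeneity $d$, on a closed manifold $E$. The elements of $\ft$ that are parallel on $E$ form a subspace of codimension at most $2d$.
\end{lemma}

\begin{proof}
We may assume that the action is effective and that $k=\dim T>2d$. The principal orbits are intrinsically flat, so their second fundamental form $\mathrm{II}$ satisfies
\[
\la \mathrm{II}(X,X),\mathrm{II}(Y,Y)\ra\leq|\mathrm{II}(X,Y)|^2 .
\]
A symmetric bilinear map $\rrr^k\times\rrr^k\to\rrr^d$ with this property vanishes on a subspace of dimension $k-d$ \cite{Fl}. Thus at each regular point $y$ there is a flat subspace $W\subset\ft$ of dimension $k-d$, and its normal space $\nu$ has dimension $2d$.

By Lemmas~\ref{l:sard} and \ref{l:affine}, we have $\nu^0=\nu$ for almost every $y$. Proposition~\ref{p:rank}(2) then gives a subspace of $W$, of dimension at least $k-2d$, on which $R_Y=0$. Along the line $\rrr Y$, an affine solution $v+tv'$ satisfies $2N_Yv'+N_Y^2(v+tv')=0$. This forces $N_Yv'=0$ and $N_Yv=0$. Hence $\mathcal{P}_y=\{Y\in\ft: N_Y=0\text{ at }y\}$ has dimension at least $k-2d$ almost everywhere.

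Take an open set on which this dimension is constant. Let $Y$ be a smooth section of $\mathcal{P}$, with derivative $Y'\in\ft$ in a direction $v$. Then $R(v,Y)=-N_{Y'}$, so $R(v,Y)Y=-N_YY'=0$ for all $v$. By \eqref{e:CS}, $R(\cdot,Y)=0$, and hence $Y'\in\mathcal{P}$. So $\mathcal{P}$ is locally constant. Its elements are parallel on an open set, and therefore everywhere.
\end{proof}

\begin{lemma}\label{l:parallel}
Let $X$ be a Killing field on $E$ with $N_X=0$ at $x$. If $X$ is parallel along a set of geodesics through $x$ whose directions span $T_xE$, then $X$ is parallel.
\end{lemma}

\begin{proof}
Suppose not, and let $a\geq1$ be the vanishing order of $N_X$ at $x$. Since $\nabla N_X=R(\cdot,X)$, \eqref{e:CS} shows that $R_X$ vanishes to order at most $2a-2$. The function $\psi=|X(x)|^2-|X|^2$ has $\frac12\nabla^2\psi=R_X+N_X^2$, and $N_X^2$ vanishes to order $2a$. Hence the leading homogeneous term of $\psi$ in normal coordinates is convex, non-negative and not identically zero. Its zero set is convex and contains lines that span $T_xE$. This is a contradiction.
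\end{proof}

A \emph{flat plane} is a tangent plane on which the exponential map is a totally geodesic isometric immersion. By analyticity, it suffices to check this on a small sector. By the rigidity case of Toponogov's theorem \cite{CE}, independent short vectors $u,w$ span a flat plane if and only if $d(\exp u,\exp w)=|u-w|$.

\begin{lemma}\label{l:corner}
If any two of the independent vectors $u_1,\dots,u_j$ span a flat plane, then the exponential map is a totally geodesic isometric immersion on their span.
\end{lemma}

\begin{proof}
Let $u,u',w$ be short vectors that pairwise span flat planes, and put $\bar u=\frac12(u+u')$. Then $\exp\bar u$ is the midpoint of $\exp u$ and $\exp u'$. By Toponogov's theorem,
\[
|\bar u-w|^2\geq d(\exp\bar u,\exp w)^2\geq\tfrac12|u-w|^2+\tfrac12|u'-w|^2-\tfrac14|u-u'|^2=|\bar u-w|^2 .
\]
So $\bar u$ and $w$ span a flat plane. By induction on the number of terms, every linear combination of the $u_i$ spans a flat plane with each $u_i$, and then with every other linear combination. Thus the exponential map preserves small distances on the span.
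\end{proof}

The next lemma is our source of flat planes.

\begin{lemma}\label{l:strips}
Let $F$ be a codimension two fixed point component of an isometric circle action on a closed manifold $E$. For a unit normal vector $v$, put $Q(w)=\la R(w,v)v,w\ra$, $w\in TF$; this form does not depend on $v$. Suppose that $F$ has a parallel vector field $\eta$ with $Q(\eta)>0$ at $x$. Then, near $x$, the form $Q$ has rank one, and every non-zero $w\in\ker Q$ spans a flat plane with every non-zero normal vector.
\end{lemma}

\begin{proof}
The quotient of a punctured tubular neighborhood of $F$ by the circle is $(0,\epsilon)\times F$, with a non-negatively curved metric $dt^2+g_t$. Here $g_t=g_0-t^2Q+O(t^3)$ is smooth up to $t=0$. Let $\bar R$ be its curvature tensor and $S$ the shape operator of the level sets of $t$. The Riccati equation $S'+S^2+\bar R(\cdot,\partial_t)\partial_t=0$ and $S(0)=0$ give $S\leq0$. By the Gauss equation, $g_t$ has non-negative curvature.

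The $g_t$-harmonic form cohomologous to the dual form of $\eta$ is therefore parallel, by Bochner's theorem. Its dual field $\eta_t$ tends to $\eta$ as $t\to0$. Planes containing $\eta_t$ have zero intrinsic curvature, so the Gauss equation gives
\[
\la S\eta_t,\eta_t\ra\la Sw,w\ra=\la S\eta_t,w\ra^2\qquad\text{for all }w .
\]
Near $x$ and for small $t>0$ we have $\la S\eta_t,\eta_t\ra<0$. Hence $S$ has rank one there.

Let $w\in\ker S$, and extend it in a parallel way in the $t$-direction. Then $\la Sw,w\ra$ has a maximum, so the Riccati equation gives $\bar R(w,\partial_t)\partial_t=0$ and $S'w=0$. It follows that $\cD=\ker S$ is a distribution on $F$ independent of $t$, and that $g_t(w,\cdot)=g_0(w,\cdot)$ for $w\in\cD$. In particular $\cD=\ker Q$.

The plane spanned by $w\in\cD$ and $\partial_t$ has zero curvature, so $\bar R(\partial_t,w)w=0$. For a section $w$ of $\cD$, the Codazzi equation now gives $S(\nabla^t_ww)=0$, where $\nabla^t$ is the connection of $g_t$. So $\nabla^t_ww\in\cD$, and the Koszul formula shows that this vector is independent of $t$. A $g_0$-geodesic $\gamma$ that starts tangent to $\cD$ thus stays tangent to $\cD$ and is a geodesic of every $g_t$. Hence $(t,\tau)\mapsto(t,\gamma(\tau))$ is a flat, totally geodesic strip. By O'Neill's formula the integrability tensor vanishes on its tangent planes, so it lifts to flat, totally geodesic strips in $E$.
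\end{proof}

\subsection{The choice of the submanifold $F_s$}\label{SS:choice}

Let $M$ be as in Theorem~A, let $T=T^k$ be a maximal torus of its isometry group, and put $d=n-k$. Then $\delta=2d-k$. Let $K$, $L$, $r$, $c$, $\ell$, $m$ be as in Theorem~B, and put $e=c-r\geq0$. From $k=m+r$, $n=m+\ell+2c$ and Theorem~B we get
\begin{equation}\label{e:delta}
\delta=2\ell+3e+c-m,\qquad 3e\leq\delta,\qquad \ell+e\leq\tfrac43\delta .
\end{equation}

Fix $x\in L$. Split the normal space of $L$ at $x$ into orthogonal $K$-invariant planes $E_1,\dots,E_c$, with weights $\omega_i\in\fk^*$. The weights span $\fk^*$, so the linear relations among them form a space of dimension $e$. Call a set $I$ of indices \emph{closed} if it contains every $i$ for which $\omega_i$ lies in the span of $\{\omega_j\}_{j\in I}$. For such a set, let $K_I\subset K$ be the subtorus with Lie algebra $\bigcap_{i\in I}\ker\omega_i$, and let $L_I$ be the component through $x$ of its fixed point set. Then $T_xL_I=T_xL\oplus\bigoplus_{i\in I}E_i$. The cohomogeneity $d_I$ of $L_I$ satisfies
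\begin{equation}\label{e:dI}
d_I\leq\ell+|I|+e,\qquad d-d_I\geq c-|I| .
\end{equation}
Let $\fp_I\subset\ft$ consist of the fields whose restriction to $L_I$ is parallel, possibly zero. By Lemma~\ref{l:2d},
\begin{equation}\label{e:pI}
\dim\fp_I\geq k-2d_I .
\end{equation}

Any complement of $\fk$ in $\fp_\emptyset$ is flat at $x$. Call an index $i$ \emph{simple} if $\omega_i$ is not proportional to any other weight. By \eqref{e:weights}, a simple index determines linear forms $\lambda_i,\beta_i$ on $\fp_\emptyset$ such that, on $E_i\cong\ccc$,
\[
N_X=\sqrt{-1}\,\lambda_i(X),\qquad R_X=\beta_i(X)^2 .
\]

\begin{proposition}\label{p:choice}
There is a set $I$ with $|I|\leq3\delta$ and the following properties.
\begin{itemize}
\item[(1)] No linear relation among the weights involves exactly one, two or three indices outside $I$. In particular, the indices outside $I$ are simple, and $I$, $I\cup\{i\}$ and $I\cup\{i,j\}$ are closed.
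\item[(2)] The forms $\beta_i$, $i\notin I$, are linearly independent on $\fp_\emptyset$.
\item[(3)] For distinct $i,j\notin I$ there is $\eta\in\fp_{I\cup\{j\}}$ with $\beta_i(\eta)\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
The Ricci curvature is positive. So by \eqref{e:pI} and \eqref{e:delta}, the form $X\mapsto\tr R_X$ on $\fp_\emptyset$ has rank
\[
\dim\fp_\emptyset-r\geq m-2\ell=c-(\delta-3e).
\]
By \eqref{e:weights}, the non-simple indices contribute at most their number to this rank. Hence we can discard at most $\delta-3e$ simple indices so that the remaining forms $\beta_i$ are independent. Let $I$ initially consist of the discarded indices.

If a relation among the weights involves one, two or three indices outside $I$, add them to $I$. This enlarges the subspace of relations that involve only indices in $I$. So the step can be performed at most $e$ times in all, even if $I$ is also enlarged in other ways. Perform it as long as possible, and call the result $I_0$. This set satisfies (1) and (2).

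Consider the $2(c-|I_0|)$ forms $\lambda_i,\beta_i$, $i\notin I_0$, restricted to $\fp_{I_0}$. If they all vanish on $X$, then $N_X=0$ and $R_X=0$ at $x$. Positivity of the Ricci curvature gives $X(x)=0$, and so $X=0$. Thus these forms span $\fp_{I_0}^*$. By \eqref{e:dI} and \eqref{e:pI}, $\dim\fp_{I_0}\geq2(c-|I_0|)-\delta$. The relations among these forms therefore form a space of dimension at most $\delta$.

We now enlarge $I_0$ by steps of two kinds. The first is the step described above. In the second, if a relation among these forms involves one or two indices outside the current set, we add them. The second kind of step occurs at most $\delta$ times. We end with a set $I$ that satisfies (1) and (2) and admits no step of either kind, and
\[
|I|\leq(\delta-3e)+3e+2\delta=3\delta .
\]

Let $i,j\notin I$ be distinct, and put $I'=(I\cup\{j\})\setminus I_0$. On $\fp_{I_0}$, the form $\beta_i$ is not in the span of the forms $\lambda_h,\beta_h$, $h\in I'$. So there is $\eta\in\fp_{I_0}$ with $\beta_i(\eta)\neq0$ and $\lambda_h(\eta)=\beta_h(\eta)=0$ for $h\in I'$. In particular $N_\eta=0$ on $T_xL_{I\cup\{j\}}$. For $h\in I'$ we have $\beta_h\neq0$ on $\fp_\emptyset$, so Lemma~\ref{l:strips} applies to $L\subset L_{\{h\}}$. Since $\eta(x)\in\ker Q$ and $N_\eta E_h=0$, the Jacobi field $\eta$ is parallel along the geodesics tangent to $E_h$ at $x$. It is also parallel along those tangent to $L_{I_0}$. By Lemma~\ref{l:parallel}, $\eta$ is parallel on $L_{I\cup\{j\}}$. This proves (3).
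\end{proof}

\subsection{Additional symmetries}\label{SS:ext}

Fix $I$ as in Proposition~\ref{p:choice}, and renumber the indices outside $I$ as $1,\dots,s$. Put
\[
B=L_I,\qquad B_i=L_{I\cup\{i\}},\qquad B_{ij}=L_{I\cup\{i,j\}} .
\]
The plane $E_i$ extends to the normal bundle of $B$ in $B_i$, which we also denote by $E_i$. It is oriented by its weight, and $\nu B=E_1\oplus\cdots\oplus E_s$. Let the torus $T^s$ act on $\nu B$ by rotating the summands separately. Through the normal exponential map, it acts on a neighborhood of $x$ in $M$.

\begin{proposition}\label{p:ext}
The action of $T^s$ is isometric near $x$.
\end{proposition}

\begin{proof}
Let $\phi\in T^s$. Any two of the weights $\omega_1,\dots,\omega_s$ are independent on the Lie algebra of $K_I$. So the restriction of $\phi$ to $B_i$ or to $B_{ij}$ agrees with an element of $K_I$, and is an isometry. We may thus assume that $s\geq3$. We will show that the metric of $M$ near $x$ is determined by the metrics of the $B_{ij}$.

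The normal bundle of $B_j$ is the parallel sum $\nu B_j=\bigoplus_{i\neq j}E_i^j$, where $E_i^j$ is the normal bundle of $B_j$ in $B_{ij}$. By Proposition~\ref{p:choice}(3), Lemma~\ref{l:strips} applies to $B_j\subset B_{ij}$. Near $x$, it gives a hyperplane field $\cD_i^j=\ker Q\subset TB_j$ whose vectors span flat planes with the vectors of $E_i^j$.

At a point $q\in B$, the rank one form $Q$ is invariant under the rotations of $E_j$. Hence
\[
\cD_i^j=\ker b_i\oplus E_j\qquad\text{at } q,
\]
where $b_i\in T_q^*B$ is defined up to sign by $b_i(w)^2=\la R(w,v)v,w\ra$, for a unit vector $v\in E_i$. At $x$, the forms $b_i$ restrict to $\pm\beta_i$ on $\fp_\emptyset$. They are therefore independent, by Proposition~\ref{p:choice}(2). Consequently $\cD^j=\bigcap_{i\neq j}\cD_i^j$ is a smooth distribution on $B_j$ near $x$, and
\begin{equation}\label{e:span}
\cD^1_x+\cdots+\cD^s_x=T_xM .
\end{equation}

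Since $E_j\subset\cD_i^j$, any non-zero vectors $u_i\in E_i$ at a point $q\in B$ near $x$ pairwise span flat planes. By Lemma~\ref{l:corner}, their span exponentiates to a totally geodesic flat. Fix $j$, put $p=\exp u_j\in B_j$, and let $u_i'\in E_i^j$ be the parallel transport of $u_i$ to $p$. Then the vectors $u_i'$, $i\neq j$, pairwise span flat planes, and
\begin{equation}\label{e:exp}
\exp_q\Big(\sum_iu_i\Big)=\exp_p\Big(\sum_{i\neq j}u_i'\Big).
\end{equation}

Identify a neighborhood of $x$ with an open subset of $\nu B_j$ by the normal exponential map of $B_j$, and let $\pi\colon\nu B_j\to B_j$ be the projection. By \eqref{e:exp}, $\phi$ becomes a bundle map that covers an isometry of $B_j$. On each summand $E_i^j$, it is the differential of the isometry $\phi|_{B_{ij}}$. Therefore $\phi$ preserves the normal connection and the distribution $\cD^j$. It follows that $\phi$ preserves the horizontal lift $A^j$ of $\cD^j$.

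Let $w^h\in A^j$ be the lift of $w\in\cD^j_p$ at $u'=\sum_{i\neq j}u_i'$. As a vector in $M$, it is the value at time $1$ of the Jacobi field along $t\mapsto\exp(tu')$ with initial value $w$ and initial derivative $0$. By Lemma~\ref{l:corner}, $u'$ and $w$ span a flat plane, so this Jacobi field is parallel. An arbitrary vector $z$ at the same point is the value of a Jacobi field with initial value $d\pi(z)$ and initial derivative normal to $B_j$. The inner product of the two fields is an affine function of $t$ with zero derivative. Hence the metric $g$ of $M$ satisfies
\[
g(w^h,z)=\la w,d\pi(z)\ra .
\]
By continuity this also holds when some $u_i'$ vanish. The right-hand side is invariant under $\phi$. So $A^j$ lies in the kernel of the bilinear form $\phi^*g-g$. This holds for every $j$, and by \eqref{e:span} the distributions $A^j$ span the tangent space at all points near $x$. Thus $\phi^*g=g$.
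\end{proof}

\subsection{Conclusion of the proof}\label{SS:end}

Let $\xi_1,\dots,\xi_s$ be the local Killing fields that generate the rotations of $E_1,\dots,E_s$. A local Killing field on a simply connected analytic manifold extends globally \cite{No}. The fields $\xi_i$ commute with $\ft$ near $x$, and hence everywhere. Since $T$ is a maximal torus, they belong to $\ft$. Each of them generates a circle.

Let $F_i$ be the component through $x$ of the common zero set of $\xi_1,\dots,\xi_i$. Then $F_i$ is a codimension two fixed point component in $F_{i-1}$, and $F_s=B$. Moreover $\dim K_I=s$, so $s=d-d_I$. By \eqref{e:delta}, \eqref{e:dI} and Proposition~\ref{p:choice},
\[
d_I\leq\ell+e+3\delta\leq\tfrac{13}{3}\delta .
\]
Write the universal cover of $F_i$ as $M_i\times\rrr^{a_i}$. The space $\fp_I$ provides $\dim\fp_I-s$ independent parallel fields on $B$. So \eqref{e:pI} gives
\begin{equation}\label{e:as}
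a_s\geq k-2d_I-s=s-\delta .
\end{equation}
Since $\dim B=d_I+k-s$, we obtain $\dim M_s\leq3d_I\leq13\delta$. This proves (1).

The lift of $\xi_i$ to $M_{i-1}\times\rrr^{a_{i-1}}$ is bounded and has zeros, so it is tangent to $M_{i-1}$. It generates a circle action on $M_{i-1}$ with a codimension two fixed point component $F'$ whose universal cover is $M_i\times\rrr^{a_i-a_{i-1}}$. We recall the structure of such actions.

\begin{theorem}[Spindeler \cite{Sp}; see also {\cite[Section 2]{DES}}]\label{t:Sp}
Let a circle act isometrically on a closed, simply connected, non-negatively curved manifold $M'$, with a fixed point component $F'$ of codimension two. There is a closed invariant submanifold $N'$, of codimension at least two, such that $M'$ is equivariantly the union of the normal disk bundles of $F'$ and $N'$ along their common boundary $P$. The group $\pi_1(F')$ is cyclic, and it is trivial if $N'$ has codimension at least three.
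\end{theorem}

Apply this to $M'=M_{i-1}$. By Grove and Halperin \cite[Corollary 6.1]{GH}, such a union is rationally elliptic if and only if $\sum_{j\geq2}\dim\pi_j(P)\otimes\mathbb{Q}$ is finite. As $P$ is a circle bundle over $F'$, this holds if and only if $M_i$ is rationally elliptic. This proves (3).

Since $\pi_1(F')$ is cyclic, $a_i-a_{i-1}$ is $0$ or $1$. Suppose that it is $1$. Then $\pi_1(F')$ is infinite, so $N'$ has codimension two. By van Kampen's theorem, $\pi_1(N')$ is normally generated by the class of an orbit of the circle, and the normal planes are consistently oriented along such an orbit. Hence the normal bundle of $N'$ is orientable. The rotations of the two normal bundles define commuting free circle actions on $P$, and therefore an action of $T^2$. Writing $S^3=(D^2\times S^1)\cup(S^1\times D^2)$, we see that the diagonal action on $S^3\times P$ is free, with quotient $M_{i-1}$. So $M_{i-1}$ is an $S^3$-extension of $M_i$.

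As $a_0=0$, this happens for at least $a_s$ values of $i$. Finally, \eqref{e:as} and $d=(n+\delta)/3$ give
\[
a_s\geq s-\delta\geq d-\tfrac{16}{3}\delta=\tfrac n3-5\delta .
\]
This proves (2) and completes the proof of Theorem~A. \qed

\section{Proof of Theorem~B}\label{S:B}

The two inequalities are equivalent, because $k=m+r$ and $n=m+\ell+2c$. We may assume that $m>0$. We will find a flat subspace of small codimension with many affine solutions, and then apply Proposition~\ref{p:rank}.

\subsection{Points of maximal dual length}

We work in the closed, totally geodesic submanifold $L$. Let $\fs$ be a complement of $\fk$ in $\ft$. Since $r$ is maximal, $\fs$ injects into $T_yL$ for every $y\in L$. Let $V$ be its image, and $H$ the $\ell$-dimensional orthogonal complement of $V$ in $T_yL$. The metric on $V$ induces an inner product $h_y$ on $\fs^*$. Thus $h(\alpha,\beta)$ is a smooth invariant function on $L$ for all $\alpha,\beta\in\fs^*$.

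Let $X,Y\in\fs$ be dual to $\alpha,\beta$ at $y$. Differentiating the inverse of a Gram matrix and using \eqref{e:K}, we find at $y$
\begin{equation}\label{e:h}
\begin{gathered}
\nabla h(\alpha,\beta)=2N_XY\in H,\\
\tfrac12\nabla^2h(\alpha,\alpha)(v,v)=\la R_Xv,v\ra-|(N_Xv)^H|^2+3|(N_Xv)^V|^2 .
\end{gathered}
\end{equation}
Let $S$ be the set of pairs $(y,\alpha)$ such that $\alpha\neq0$ and $h(\alpha,\alpha)$ attains its maximum on $L$ at $y$. For such a pair, put
\[
G=\nabla^2h(\alpha,\alpha)\leq0,\qquad W=\{Y\in\fs:N_XY=0\},\qquad U=N_XV,\qquad\rho=\dim U .
\]
Then $X\in W$, $\dim W=m-\rho$ and $V\subset\ker G$. Below, $\ker N_X$ is taken in $T_yL$.

\begin{lemma}\label{l:max}
We have $\ker N_X\subset\ker G$. The projection of $\ker N_X$ to $H$ has dimension at least $\rho$, and $2\rho\leq\ell$. If $v\in\ker N_X$, then $(\exp tv,\alpha)\in S$ for small $t$.
\end{lemma}

\begin{proof}
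The first assertion follows from \eqref{e:h} and $G\leq0\leq R_X$. The same formula shows that $(N_Xv)^H=0$ implies $N_Xv=0$. Hence $\dim\ker N_X\geq m$. Since $\ker N_X\cap V$ has dimension $m-\rho$, the projection of $\ker N_X$ to $H$ has dimension at least $\rho$. This projection is orthogonal to $U\subset H$, so $2\rho\leq\ell$.

If $N_Xv=0$, the Jacobi field $X$ along $\exp tv$ has zero initial derivative. By the second Rauch comparison theorem, $|X|\leq|X(y)|$ for small $t$. At these points $h(\alpha,\alpha)\geq\alpha(X)^2/|X|^2\geq h_y(\alpha,\alpha)$.
\end{proof}

\begin{lemma}\label{l:generic}
For almost every $\alpha$, the subspace $W$ is flat at $y$ whenever $(y,\alpha)\in S$.
\end{lemma}

\begin{proof}
Partition $S$ into finitely many subsets on which $\rho$ and the rank of $G$ are constant. By Lemma~\ref{l:sard}, we may assume that the tangent space at $(y,\alpha)$ of the relevant subset projects onto $\fs^*$.

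Let $Y\in W$, with dual form $\beta$, and put $u=N_YY$. By \eqref{e:K}, $\la R_XY,Y\ra=0$, so $R(X,Y)Y=0$. The fields commute, so $R(X,Y)Y=N_XN_YY-N_YN_XY=N_Xu$. Thus $u\in\ker N_X$. In particular $u\in\ker G$ and $u\perp U$.

Choose a tangent vector $(\dot y,\beta)$. Differentiating the identity $\nabla h(\alpha,\alpha)=0$ gives $G\dot y=-2\nabla h(\alpha,\beta)=0$. Since $G$ has constant rank,
\[
\nabla^3h(\alpha,\alpha)(\dot y,\dot y,u)+2\nabla^2h(\alpha,\beta)(\dot y,u)=0 .
\]
At a maximum, the third derivative of a function is symmetric and vanishes on the kernel of the Hessian. So $\nabla^2h(\alpha,\beta)(\dot y,u)=0$.

The map $\gamma\mapsto\nabla h(\alpha,\gamma)$ also has constant rank. Its kernel contains $\beta$, and its image $U$ is orthogonal to $u$. Therefore
\[
0=\nabla^2h(\alpha,\beta)(\dot y,u)+\la\nabla h(\beta,\beta),u\ra=2|u|^2 .
\]
Hence $N_YY=0$ for all $Y\in W$, and the lemma follows by polarization.
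\end{proof}

\subsection{The dimension count}

Let $S'\subset S$ consist of the pairs for which $\alpha$ satisfies the conclusion of Lemma~\ref{l:generic}, and partition $S'$ according to the value of $\rho$. Choose $\alpha$ that satisfies this conclusion, and that also satisfies the conclusion of Lemma~\ref{l:sard} for each of these subsets. Among the maximum points of $h(\alpha,\alpha)$, choose $y$ with $\rho$ as large as possible. Let $Z\subset T_yL$ be the projection of the tangent space at $(y,\alpha)$ of the subset that contains this pair.

The space $Z$ contains $V$, by invariance. It contains $\ker N_X$, by Lemma~\ref{l:max} and the choice of $y$. Both subspaces lie in $\ker G$, and their sum has dimension at least $m+\rho$. Moreover, for each $\beta\in\fs^*$ there is $\dot y\in Z$ with $G\dot y=-2\nabla h(\alpha,\beta)$. So $G(Z)\supset U$, and
\[
\dim Z\geq m+2\rho .
\]

Let $\nu'$ be the orthogonal complement of $W$ in $T_yL$, which has dimension $\ell+\rho$. On our subset, $W$ is the kernel of a family of linear maps of constant rank. Near $(y,\alpha)$ it is therefore the restriction of a smooth map to the Grassmannian. By Lemma~\ref{l:affine}, applied in $L$, the normal part of every vector of $Z$ is the initial value of an affine solution with values in $\nu'$. Hence
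\[
\dim\nu^0\geq\dim Z-\dim W\geq3\rho .
\]
Proposition~\ref{p:rank}(2) now gives $\rk(\nu'\otimes\ccc)\leq\ell-\rho/2$.

The subspace $W$ is also flat at $y$ in $M$. Its normal space there is the sum of $\nu'$ and the normal space of $L$, and the latter has rank at most $c$ by \eqref{e:weights}. Since the Ricci curvature of $M$ is positive,
\[
m-\rho=\dim W\leq c+\ell-\tfrac12\rho .
\]
Together with $2\rho\leq\ell$, this gives $m\leq c+\frac54\ell$. \qed

\end{document}
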